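# Quillen's theorem for algebraic cobordism over every Noetherian local ring and over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the geometric algebraic cobordism ring of every Noetherian local ring is the Lazard ring $\mathbb L$, as conjectured by Annala. For a Dedekind domain $R$ it is $\mathbb L\oplus(\mathbb L\otimes\operatorname{Pic}R)$, so for $\mathbb Z$ it is $\mathbb L$. We also prove that the original Levine–Morel ring of every field is $\mathbb L$. No prime is inverted. The proof uses no resolution of singularities, weak factorization, alterations or motivic homotopy theory.

## 1. Introduction

Rodriguez [Ro] constructs arithmetic cobordism as an extension of algebraic cobordism by currents. He works over a number field instead of its ring of integers, because "even the geometric version" of the required properties is unknown over a Dedekind domain [Ro, §3.2]. The most basic such property is the value of the theory on the base. We determine that value. We do not treat the archimedean part of his construction.

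Let $R$ be a Noetherian ring of finite Krull dimension. Let $\Omega_*(R)$ be the ring generated by projective quasi-smooth derived $R$-schemes, graded by relative virtual dimension, modulo the double point relations
$$[W_0]=[D_1]+[D_2]-[\mathbb P_{D_1\cap D_2}(\mathcal O(D_1)\oplus\mathcal O)].$$
Here $W\to\mathbb P^1_R$ is projective and quasi-smooth, with $W_\infty=D_1+D_2$. This is the universal precobordism ring of Annala and Yokura; see [A1] and [A2, §2.3]. Annala's algebraic cobordism ring is a quotient of it. The formal group law of the theory gives a map $\mathbb L\to\Omega_*(R)$.

**Theorem A.** *Suppose $\operatorname{Spec}R$ is connected. Put $\delta=\dim R/J$, where $J$ is the Jacobson radical.*

1. *$\Omega_n(R)=0$ for $n<-\delta$, and $\Omega_*(R)$ is generated as an $\mathbb L$-module in degrees $-\delta,\dots,0$.*
2. *If $\delta\le1$, there is an isomorphism*
$$\mathbb L\oplus(\mathbb L\otimes\operatorname{Pic}R)\xrightarrow{\ \sim\ }\Omega_*(R),\qquad(a,\,a'\otimes L)\mapsto a+a'c_1(L).$$

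*In particular $\Omega_*(R)=\mathbb L$ for every Noetherian local ring and for $R=\mathbb Z$. The same statements hold for Annala's quotient.*

Thus two regular projective flat $\mathbb Z$-schemes are cobordant over $\mathbb Z$ exactly when their complex fibres have the same Chern numbers.

**Theorem B.** *For every field $k$, the map $\mathbb L\to\Omega^{LM}_*(k)$ to the Levine–Morel ring, which is defined using only smooth varieties, is an isomorphism.*

### Previous results

Quillen proved $MU_*\cong\mathbb L$. Levine and Morel [LM, §4.3] proved injectivity in Theorem B for all fields. They proved surjectivity in characteristic zero, using resolution and weak factorization.

The local case of Theorem A is Conjecture 1.1 of [A2]. It was known only for fields of characteristic zero. After inverting the residue characteristic, Annala proved it in degrees $\le2$ for fields, and in degrees $\le0$ for excellent henselian discrete valuation rings with perfect residue field.

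For the spectrum $\mathrm{MGL}$, Bachmann and Hopkins [BH] recently proved the integral Hopkins–Morel theorem, which gives $\mathrm{MGL}_{2*,*}(k)=\mathbb L$. Chen and Ding [CD] extended this to regular local rings, assuming the resolution theorem announced in December 2026. These results give no upper bound for the geometric rings, whose maps to $\mathrm{MGL}$ were not known to be injective outside the case of fields of characteristic zero. Theorem A also covers singular, non-reduced and non-excellent rings.

### Method

We show that in each positive degree, cobordism modulo $\mathbb L_{>0}$ has bounded exponent (§4) and is divisible (§6). It is therefore zero.

Divisibility is the strategy of Quillen [Q], who used the cyclic group acting on $Z^p$. That argument breaks down when $p$ is not invertible. The main new ingredient is a proper stack $H$ of non-constant maps to $Z$ from certain subschemes of length $p$ of an affine line. Its stabilizers have order less than $p$, even in characteristic $p$. For $p=2$ and $Z$ smooth it is $\operatorname{Hilb}^2Z$, which underlies Vishik's symmetric operations [V].

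The equation of these subschemes is the Kummer–Artin–Schreier equation of [SOS]. The linking construction in §4 is in the spirit of Hironaka [Hi], and Chen and Ding [CD, Theorem 3.1] use it in negative virtual dimension. The slicing of stacks in §5 follows an idea of Kresch and Vistoli [KV].

## 2. Conventions and quoted results

Fibre products and zero loci are derived unless stated otherwise. We write $\dim V$ for the Krull dimension of the truncation $V_{\rm cl}$, with $\dim\emptyset=-\infty$. We write $\operatorname{vdim}V$ for the virtual dimension over $R$. The bundle $\mathbb P(\mathcal E)$ parametrizes lines in $\mathcal E$.

**(F1)** ([A1], [A2, §2.3].) $\Omega_*(R)$ is the value on $\operatorname{Spec}R$ of a theory with pullbacks, pushforwards along projective quasi-smooth maps, and a projection formula. The class $c_1(L)$ is nilpotent and is represented by the zero locus of any section. First Chern classes obey a formal group law defined over $\Omega_*(\mathbb Z)$.

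**(F2)** ([KR, §4.1], [A2, §2.2].) Let $Z\to V$ be a quasi-smooth closed immersion of codimension $c\ge1$, with normal bundle $\mathcal N$. The map $\operatorname{Bl}_ZV\to V$ is projective and quasi-smooth, commutes with base change, and is an isomorphism off $Z$. Its exceptional divisor is $E=\mathbb P(\mathcal N)$. The bundle $\mathcal O(-E)$ is relatively ample and restricts to $\mathcal O(1)$ on $E$.

The deformation space $\operatorname{Bl}_{Z\times\infty}(V\times\mathbb P^1)$ has fibre $V$ over $0$. Its fibre over $\infty$ is the sum of the divisors $\operatorname{Bl}_ZV$ and $\mathbb P(\mathcal N\oplus\mathcal O)$. It contains $Z\times\mathbb P^1$, which misses the first divisor and meets the second in the zero section.

**(F3)** ([A3], [Kh].) On a projective derived $R$-scheme, $K_0$ of perfect complexes is the Grothendieck group of vector bundles. It satisfies the projective bundle theorem.

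**(F4)** ([AOV], [Al, Theorem 10.3].) A proper classical stack over $R$ whose geometric stabilizers are groups $\mu_r$ has a proper coarse space. Pushforward to the coarse space is exact and preserves coherence. A line bundle on which all stabilizers act trivially descends to the coarse space.

If $V$ is projective and quasi-smooth, the sheaves $\pi_i\mathcal O_V$ are coherent and almost all zero. By Serre vanishing, for $L$ ample and $d\gg0$, every section of $L^d$ on $V_{\rm cl}$ lifts to $V$. In particular $L^d$ has a section that is nonzero at finitely many prescribed points, for all $d\gg0$.

## 3. The additive theory

Let $\mathcal C$ be one of the following classes of projective derived $R$-schemes.

- $\mathcal Q$: all quasi-smooth ones.
- $\mathcal Q_\varepsilon$, for an integer $\varepsilon\ge\dim R$: the quasi-smooth ones whose connected components satisfy $\dim\le\operatorname{vdim}+\varepsilon$.
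- $\mathcal Sm$: the smooth ones, when $R=k$ is a field. Until §7 this field is assumed infinite.

If $V\in\mathcal C$ and $V'\to V$ is smooth and projective, then $V'\in\mathcal C$. If $Z,V\in\mathcal C$ in (F2), then the blow-up and the deformation space lie in $\mathcal C$.

Write $\operatorname{Sym}(V)$ for the symmetric algebra of the abelian group $\operatorname{Pic}V$, with generators $c_1(L)$. For $X\in\mathcal C$, let $A_*(X)$ be the abelian group generated by symbols $[V\to X;\alpha]$, with $V\in\mathcal C$ and $\alpha\in\operatorname{Sym}(V)$. The symbols are invariant under isomorphism, and additive in $\alpha$ and in disjoint unions. They also satisfy
$$[V;c_1(L)\alpha]=[D;\alpha|_D]\tag{Sect}$$
whenever $D\in\mathcal C$ is the zero locus of a section of $L$. The degree of a symbol is $\operatorname{vdim}V-\deg\alpha$. We write $[V]=[V;1]$ and $A_*(R)=A_*(\operatorname{Spec}R)$.

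These groups have pushforwards, smooth pullbacks and an action of $\operatorname{Sym}(X)$. Base change and the projection formula hold on symbols.

**Lemma 3.1.** *If $\alpha\in\operatorname{Sym}^r(V)$, then $\alpha[V]$ is an integral combination of classes $[V'\to V]$ with $\dim V'\le\dim V-r$. In particular it vanishes if $r>\dim V$.*

*Proof.* Ample bundles generate $\operatorname{Pic}V$. If $L$ is ample and $d\gg0$, then $L^d$ has a section whose zero locus contains no irreducible component of $V$. For $\mathcal Sm$ we take this locus smooth, by Bertini. It lies in $\mathcal C$ and has smaller dimension. Now use $c_1(L)=c_1(L^{d+1})-c_1(L^d)$ and induction on $r$. ∎

Thus $A_n(R)$ is generated by the classes $[Z]$ with $\operatorname{vdim}Z=n$. Applying (Sect) to the deformation space gives
$$[V]=[\operatorname{Bl}_ZV]+[\mathbb P(\mathcal N\oplus\mathcal O)]\quad\text{in }A_*(V).\tag{3.1}$$

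For a bundle $\mathcal E$ of rank $r\ge1$ on $X$, let $\pi:\mathbb P(\mathcal E)\to X$ be the projection and $t=c_1(\mathcal O(1))$. Put $\sigma_j(\mathcal E)=\pi_*t^j\pi^*$. These operators commute with one another, with $\operatorname{Sym}(X)$, with pushforward and with smooth pullback.

**Proposition 3.2.** *We have $\sigma_j(\mathcal E)=0$ for $0\le j<r-1$, and $\sigma_{r-1}(\mathcal E)=1$.*

*Proof.* It suffices to evaluate the operators on $[X]$, for all $X\in\mathcal C$.

*Step 1: a formula for flagged bundles.* Suppose $\mathcal E$ has a full flag, with quotients of classes $\ell_1,\dots,\ell_r$. In $\mathbb P(\mathcal E\oplus\mathcal O^K)$, successive divisors cut out $\mathbb P(\mathcal E)$ with class $t^K$. They also cut out $X\times\mathbb P^{K-1}$, with class $e(t)=\prod(t+\ell_i)$.

Divide: $t^{j+K}=e(t)g(t)+\rho(t)$. For large $K$ the coefficients of $\rho$ have degree greater than $\dim X$, so they contribute zero by Lemma 3.1. Hence
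$$\sigma_j(\mathcal E)[X]=[X\times\mathbb P^{K-1};g(t)],\qquad g(t)=\sum_{i=0}^{j+K-r}(-1)^i\,\mathsf h_i(\ell)\,t^{j+K-r-i},\tag{3.2}$$
where $\mathsf h_i$ is the complete symmetric polynomial.

*Step 2: projective spaces vanish.* Apply (3.1) to the zero section of $\mathbb P(L\oplus\mathcal O)$. This section is a divisor, so we get $[\mathbb P(L\oplus\mathcal O)]=0$. Take $L=\mathcal O(1)$ on $X\times\mathbb P^m$, apply (3.2) with $j=0$, and push forward to $X$:
$$\sum_{i=0}^m(-1)^i[X\times\mathbb P^{m-i}\times\mathbb P^{i+1}]=0 .$$
By induction, $[X\times\mathbb P^m]=0$ in $A_*(X)$ for all $X$ and all $m>0$. So only the term $t^{K-1}$ contributes to (3.2). This proves the proposition for flagged bundles.

*Step 3: the general case.* Let $\theta$ be $\sigma_j(\mathcal E)$ with $j<r-1$, or $\sigma_{r-1}(\mathcal E)-1$. Suppose $\mathcal E$ has a flagged subbundle with quotient $\mathcal F$ of rank $q$. We prove $\theta[X]=0$ by induction on $q$ and, for fixed $q$, on $\dim X$. The case $q\le1$ is done.

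Choose a surjection $\mathcal O^{m+1}\to\mathcal F\otimes L$. On $X\times\mathbb P^m$, the universal section $\mathcal O(-1)\to\mathcal F\otimes L$ vanishes on a subscheme $Z$ that is smooth over $X$ of relative dimension $m-q$. Let $B$ be the blow-up along $Z$ and $h$ the hyperplane class. By (3.1), $[X]$ is the pushforward of
$$h^m[B]+\sigma_0(\mathcal N\oplus\mathcal O)\,h^m[Z].$$
On $B$ the bundle $\mathcal F$ has a line subbundle, so $\theta$ kills the first term by induction on $q$. By Lemma 3.1, $h^m[Z]$ is a combination of schemes of dimension at most $\dim X-q$. So $\theta$ kills the second term by induction on dimension. ∎

In particular (3.1) becomes $[\operatorname{Bl}_ZV]=[V]$.

Define Chern operators by $c(\mathcal E)=\big(\sum_{i\ge0}\sigma_{r-1+i}(\mathcal E)\big)^{-1}$. For flagged bundles, (3.2) gives $c(\mathcal E)=\prod(1+\ell_i)$. Pullback to a flag bundle is injective by Proposition 3.2. So the splitting principle and the Whitney formula hold, the Chern operators are defined on $K_0(X)$, and $c_1(\mathcal E)=c_1(\det\mathcal E)$.

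The usual proof of Riemann–Roch without denominators now applies.

**Lemma 3.3.** *For a quasi-smooth closed immersion $Z\to V$ in $\mathcal C$ of codimension $c\ge1$,*
$$c_c(\mathcal O_Z)[V]=(-1)^{c-1}(c-1)!\,[Z].$$

*Proof.* On the deformation space, apply $c_c(\mathcal O_{Z\times\mathbb P^1})$ to the equal classes of the fibres over $0$ and $\infty$. The complex restricts to $\mathcal O_Z$ on $V$ and to zero on $\operatorname{Bl}_ZV$. On $\mathbb P(\mathcal N\oplus\mathcal O)$ it has the Koszul class $\sum(-1)^i\Lambda^i(\mathcal N(1)^\vee)$.

By an identity of symmetric functions [Fu, Example 15.3.1], the $c$-th Chern class of this Koszul class is $(-1)^{c-1}(c-1)!\,c_c(\mathcal N(1))$. Finally, $c_c(\mathcal N(1))=t^c+c_1(\mathcal N)t^{c-1}+\cdots$ pushes forward to $[Z]$ by Proposition 3.2. ∎

## 4. Bounded exponent

**Proposition 4.1.** *For $\mathcal Sm$, the group $A_0(k)$ is generated by $[\operatorname{Spec}k]$, and $n!\,A_n(k)=0$ for $n>0$.*

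*Proof.* The spectrum of a finite separable extension is a divisor in $\mathbb P^1$. This gives the first claim.

A smooth projective $n$-fold $Z$ embeds in $\mathbb P^{2n+1}$, whose $K_0$ is generated by the $\mathcal O(i)$. So $c_{n+1}(\mathcal O_Z)$ is an integer multiple of $h^{n+1}$. By Lemma 3.3, $n![Z]$ is a multiple of $[\mathbb P^n]=0$. ∎

A quasi-smooth scheme need not embed in bounded codimension, so we must modify it first. Let $\operatorname{vdim}Z=n$. Embed $Z$ in $\mathbb P^M_R$ with $c=M-n\ge1$. Let $B$ be the blow-up and $e=c_1(\mathcal O(E))$. Since $(-e)^j[B]=-t^{j-1}[E]$ for $j\ge1$, Proposition 3.2 gives, for every integer $d$,
$$[B;(dh-e)^c]=d^c[\mathbb P^M;h^c]-[Z]\quad\text{in }A_n(R).\tag{4.1}$$
The class $[\mathbb P^M;h^c]$ equals $[\operatorname{Spec}R]$ if $n=0$, and is zero otherwise.

**Proposition 4.2.** *For $\mathcal Q_\varepsilon$, we have $A_n(R)=0$ when $n<-\dim R$.*

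*Proof.* We have $\dim B\le\max(\dim R+M,\ \dim Z+c-1)$. By (4.1) and Lemma 3.1, $[Z]$ is a combination of schemes of dimension at most $\max(\dim R+n,\ \dim Z-1)$. Since $\dim R+n<0$, induction on $\dim Z$ finishes the proof. ∎

Let $\Theta_n\subset A_n(R)$ be generated by the classes $\gamma[\operatorname{Spec}R]$, where $\gamma$ is a monomial of degree $-n$ in Chern classes of bundles on $\operatorname{Spec}R$. Thus $\Theta_n=0$ for $n>0$.

**Proposition 4.3.** *Take $\mathcal C=\mathcal Q$, with $R$ and $\delta$ as in Theorem A.*

1. *$A_n(R)=0$ for $n<-\delta$.*
2. *$(n+\delta)!\,A_n(R)\subset\Theta_n$ for $n\ge\max(-1,-\delta)$.*

*Proof.* It suffices to prove this after localizing at each prime $p$.

*Step 1: families.* A *family* is a projective quasi-smooth map $Z\to S$ of relative virtual dimension $n$, where $S=\prod_j\mathbb P^{m_j}_R$. Put $\mu=\sum m_j$. Define
$$\langle Z\rangle=\big[Z;\textstyle\prod_jh_j^{m_j}\big]\in A_n(R).$$
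This is the class of the fibre over a coordinate $R$-point of $S$. Every generator of $A_n(R)$ arises in this way, with $\mu=0$.

For an $S$-scheme $Y$ put $|Y|=\sup_x\dim Y_x-\mu$, where $x$ runs over the geometric points of $\operatorname{Spec}R$. All dimension counts below concern classical truncations. Set
$$a=|Z|,\qquad b=|(Z\times_SZ)\smallsetminus\Delta|,\qquad\tau=|T_{Z/S}|,$$
where $T_{Z/S}=\operatorname{Spec}\operatorname{Sym}\Omega^1_{Z/S}$ is the total Zariski tangent space.

*Step 2: linking.* Embed $Z$ in $\mathbb P^M\times S$ with $c=M-n\ge1$, and let $B$ be the blow-up. For large $d$, the bundle $L=\mathcal O(d,\dots,d)(-E)$ is ample on $B$. Choose $q$ prime to $p$ and sections $f_0,\dots,f_m$ of $L^q$ that embed $B_{\rm cl}$ in $\mathbb P^m_R$.

Put $S'=S\times(\mathbb P^m)^c$. Define $Z'\subset B\times(\mathbb P^m)^c$ by the $c$ equations $\sum_iy_{ji}f_i=0$, where $y_{j0},\dots,y_{jm}$ are the coordinates on the $j$-th new factor. Then $Z'\to S'$ is a family. By (4.1),
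$$\langle Z'\rangle=-q^c\langle Z\rangle,$$
up to a multiple of $[\operatorname{Spec}R]$ when $n=0$. So we may replace $Z$ by $Z'$.

The scheme $B$ is the union of an open subset of $\mathbb P^M\times S$ and the $\mathbb P^{c-1}$-bundle $E$ over $Z$. Since $E$ is locally given by one equation, its tangent spaces have codimension at most one in those of $B$. Hence
$$\begin{aligned}|B|&\le\max(M,\ a+c-1),\\ |B\times_SB|&\le\max(2M,\ M+a+c-1,\ a+2c-2,\ b+2c-2),\\ |T_{B/S}|&\le\max(2M,\ \tau+2c-1).\end{aligned}$$
A point of $B$ imposes $c$ independent linear conditions on $(\mathbb P^m)^c$. Two distinct points, or a point with a nonzero tangent vector, impose $2c$. So the invariants of $Z'\to S'$ satisfy
$$a'\le\max(n,a-1),\qquad b'\le\max(2n,\,n+a-1,\,a-2,\,b-2),\qquad\tau'\le\max(a',2n,\tau-1).$$
After finitely many repetitions we have $a\le n$. If $n\ge-1$, further repetitions also give $b\le2n$ and $\tau\le2n+1$.

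*Step 3: avoiding a small set.* Let $\Sigma\subset S$ be closed, with $|\Sigma|<-\delta$. The part of $\Sigma$ over $\operatorname{Spec}R/J$ has dimension less than $\mu$. Choose successively $\mu$ hypersurfaces of degrees prime to $p$, with $m_j$ of them pulled back from the $j$-th factor. Choose each to contain no component of what remains of this part of $\Sigma$.

Let $X\subset S$ be their derived intersection. The image of $X\cap\Sigma$ in $\operatorname{Spec}R$ is closed and contains no closed point, so $X\cap\Sigma=\emptyset$. By (Sect), $[Z\times_SX]=v\langle Z\rangle$, where $v$ is the product of the degrees.

If $n<-\delta$, take $\Sigma$ to be the image of $Z$. Then $Z\times_SX$ is empty, which proves (1).

*Step 4: projection.* Now let $n\ge\max(-1,-\delta)$, and put $N=2n+\delta+1\ge0$. Embed $Z$ in some $\mathbb P^m_R$. Multiply $S$ and $Z$ by the projective space of $(N+1)$-tuples of linear forms on $\mathbb P^m$. This does not change $\langle Z\rangle$, $a$, $b$ or $\tau$.

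Let $\Sigma\subset S$ be the closed set of points where one of the following happens:

- the forms have a common zero on the fibre of $Z$;
- the forms have rank at most $1$ on some length two subscheme of the geometric fibre.

For a given point or subscheme, these conditions have codimension $N+1$ and $N$ respectively. Also $|\operatorname{Hilb}^2(Z_{\rm cl}/S)|\le\max(b,\tau-1)\le2n$. Hence
$$|\Sigma|\le\max(n-N-1,\ 2n-N)<-\delta .$$
Take $X$ as in Step 3. The forms define a closed immersion $Z_X\to\mathbb P^N\times X$, of codimension $c=n+\delta+1$.

*Step 5: Riemann–Roch.* By (F3), the map $\xi\mapsto(\operatorname{pr}_*\xi(i))_{0\le i\le N}$ identifies $K_0(\mathbb P^N\times X)$ with $K_0(X)^{N+1}$. The same holds over $S$, compatibly with restriction. The components of $\mathcal O_{Z_X}$ are the restrictions of the pushforwards of $\mathcal O_Z(i)$ to $S$. So $\mathcal O_{Z_X}$ is the restriction of some $\xi\in K_0(\mathbb P^N\times S)$.

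Let $\xi_0\in K_0(\mathbb P^N_R)$ be the restriction of $\xi$ to a coordinate point of $S$. By Lemma 3.3 and (Sect),
$$(n+\delta)!\,v\langle Z\rangle=\pm\,v\operatorname{pr}_*\big(c_c(\xi_0)[\mathbb P^N_R]\big).$$
By (F3) again, $c_c(\xi_0)$ is a polynomial in $h$ and in Chern classes of bundles on $\operatorname{Spec}R$. Only the coefficient of $h^N$ survives pushforward, and it lies in $\Theta_n$. ∎

## 5. Integration on orbifolds

In §§5–6 we fix a prime $p$, take $\mathcal C=\mathcal Q$ or $\mathcal Sm$, and write $A=A_*(R)\otimes\mathbb Z_{(p)}$.

An *orbifold* is a derived Artin stack $\mathcal Y$ with a line bundle $\lambda$, such that:

- $\mathcal Y$ is quasi-smooth over $R$, and is smooth if $\mathcal C=\mathcal Sm$;
- each geometric stabilizer acts on $\lambda$ through an isomorphism onto some $\mu_r$ with $r<p$;
- $\mathcal Y_{\rm cl}$ is proper and its coarse space is projective.

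Projective bundles over an orbifold are orbifolds. So are its quasi-smooth closed substacks, or its smooth ones in the case $\mathcal Sm$. We always give them the pulled-back $\lambda$.

By (F4), the $(p-1)!$-th power of any line bundle descends from $\mathcal Y_{\rm cl}$ to the coarse space. Call the bundle *ample* if this descent is ample. Ample bundles generate $\operatorname{Pic}\mathcal Y$. If $L$ is ample and $d$ is a large multiple of $(p-1)!$, then sections of $L^d$ lift from $\mathcal Y_{\rm cl}$ to $\mathcal Y$, by (F4) and Serre vanishing.

**Proposition 5.1.** *There are additive maps $\int_{\mathcal Y}:\operatorname{Sym}(\mathcal Y)\to A$, sending $\alpha$ to a class of degree $\operatorname{vdim}\mathcal Y-\deg\alpha$, with the following properties.*

- **(a)** *If $\mathcal Y$ is a derived scheme, then $\int_{\mathcal Y}\alpha=[\mathcal Y;\alpha]$.*
- **(b)** *If an orbifold $\mathcal D\subset\mathcal Y$ is the zero locus of a section of $L$, then $\int_{\mathcal Y}c_1(L)\alpha=\int_{\mathcal D}\alpha$.*
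- **(c)** *If $\mathcal E$ has rank $r$ and $\alpha\in\operatorname{Sym}(\mathcal Y)$, then $\int_{\mathbb P(\mathcal E)}c_1(\mathcal O(1))^j\alpha$ is $0$ for $j<r-1$ and is $\int_{\mathcal Y}\alpha$ for $j=r-1$.*

*Proof.* *Step 1: classes of high degree.* Fix a closed subset $\Sigma$ of the coarse space that contains all points with nontrivial stabilizer. Fix an integer $s\ge\max(\dim\Sigma,0)$.

Call a finite system $f=(f_i)$ of sections of line bundles *admissible* if, for every subset $I$ of the indices, the zero locus of $(f_i)_{i\in I}$ meets $\Sigma$ in dimension at most $s-\#I$. For $\mathcal Sm$ we also require these loci to be smooth off $\Sigma$. If $f$ has more than $s$ members, its zero locus $V(f)$ misses $\Sigma$ and belongs to $\mathcal C$.

Given an ample $L$, finitely many admissible systems can be extended simultaneously by one section of some $L^d$ with $p\nmid d$. This follows from prime avoidance on the coarse space and, for $\mathcal Sm$, Bertini's theorem off $\Sigma$. The same choice can be made to work on finitely many closed suborbifolds.

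Let $m\ge s+2$ and let $L_1,\dots,L_m$ be ample. Choose an admissible system $f_i\in\Gamma(L_i^{d_i})$ with $p\nmid d_i$, and put
$$\int'c_1(L_1)\cdots c_1(L_m)=\frac{[V(f)]}{d_1\cdots d_m}.$$
Omitting $f_j$ leaves a zero locus $V_j\in\mathcal C$, and $[V(f)]/d_j=[V_j;c_1(L_j)]$. So the value is unchanged if $(d_j,f_j)$ alone is replaced, and it is additive in $L_j$.

Given two systems $f$ and $f'$, choose a third system $g$ such that $(f,g)$ and $(f',g)$ are admissible. Exchanging one section at a time shows that all three give the same value. So $\int'$ is well defined, and it extends additively to $\operatorname{Sym}^{\ge s+2}(\mathcal Y)$. Different choices of $(\Sigma,s)$ agree where both apply, because a system can be chosen admissible for both.

Now let $f$ be an admissible system of $m\ge s+2$ sections of arbitrary line bundles $L_i$. We claim that
$$\int'c_1(L_1)\cdots c_1(L_m)\,\gamma=[V(f);\gamma]\qquad\text{for all }\gamma\in\operatorname{Sym}(\mathcal Y).\tag{5.1}$$
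For $\gamma=1$, induct on the number of non-ample $L_j$, using $[V(f)]=[V_j;c_1(L_j)]$ and writing $L_j$ as a quotient of ample bundles. For general $\gamma$, reduce to a product of ample classes and extend the system.

Properties (a)–(c) for $\int'$ follow from (5.1) when $\deg\alpha-s$ is large enough. For (b), choose a system that is also admissible on $\mathcal D$, and apply (Sect) on $V(f)$. For (c), the pullback of an admissible system to $\mathbb P(\mathcal E)$ is admissible for the preimage of $\Sigma$ and the integer $s+r-1$. Then apply Proposition 3.2 on $V(f)$.

*Step 2: all classes.* Let $\mathcal Y_N=\mathbb P(\lambda^{\oplus N}\oplus\mathcal O^{\oplus N})$, with hyperplane class $h$. Since stabilizers act faithfully on $\lambda$, all nontrivial stabilizers of $\mathcal Y_N$ lie in $\mathbb P(\lambda^{\oplus N})\sqcup\mathbb P(\mathcal O^{\oplus N})$. So on $\mathcal Y_N$ we can take $s=N+\text{constant}$. For large $N$, define
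$$\int_{\mathcal Y}\alpha=\int'_{\mathcal Y_N}h^N\,(h+c_1(\lambda))^{N-1}\,\alpha .$$
The integrand has degree at least $2N-1$, which exceeds $s$ by as much as we like.

The stack $\mathcal Y_N$ is cut out of $\mathcal Y_{N+1}$ by sections of $\mathcal O(1)$ and $\lambda(1)$. So the definition is independent of $N$. Properties (b) and (c) follow from Step 1, and (a) follows from Step 1 and Proposition 3.2. ∎

## 6. Divisibility

**Theorem 6.1.** *For $\mathcal C=\mathcal Q$ or $\mathcal Sm$, and $n>0$, the group $A_n(R)\otimes\mathbb Z_{(p)}$ is $p$-divisible.*

We first record a transfer. Let $R'=R[x]/(f)$, with $f$ monic of degree $d$. For $\mathcal Sm$, assume $R'$ is a separable field extension. Base change and restriction of scalars give maps
$$A_*(R)\to A_*(R')\to A_*(R)\quad\text{whose composite is multiplication by }d,\tag{6.1}$$
because $V_{R'}$ is a divisor of class $dh$ in $V\times\mathbb P^1$.

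Apply this to the $p$-th cyclotomic polynomial or, for $\mathcal Sm$, to an irreducible factor of it. We may then assume that $R$ is an algebra over the cyclotomic ring $\mathbb Z[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. The image of $\zeta$ in $R$ is allowed to be $1$.

Fix $Z\in\mathcal C$ with $\operatorname{vdim}Z=n>0$.

### 6.1. A family of subschemes of length $p$

Put $\varpi=\zeta-1$ and $\nu_j=(\zeta^j-1)/\varpi$. For $0\le i<j<p$, the difference $\nu_j-\nu_i$ is a unit of $\mathbb Z[\zeta]$. Define
$$\Psi(x,u)=\frac{(\varpi x+u)^p-u^p}{\varpi^p}=\prod_{j=0}^{p-1}(x-\nu_ju)\ \in\mathbb Z[\zeta][x,u].$$
The first expression gives $\Psi(x+a,u)=\Psi(x,u+\varpi a)+\Psi(a,u)$. So $G=\mathbb G_a\rtimes\mathbb G_m$ acts on $\mathbb A^3$ by
$$a\cdot(x,u,w)=(x-a,\ u+\varpi a,\ w-\Psi(a,u)),\qquad z\cdot(x,u,w)=(zx,\,zu,\,z^pw).$$
The action descends to $\mathbb A^2_{u,w}$. It preserves $D=\{\Psi(x,u)=w\}$, which is finite and flat of degree $p$ over $\mathbb A^2$.

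Let $\operatorname{Map}(D,Z)\to\mathbb A^2$ be the derived scheme of maps from the fibres of $D$ to $Z$. It is quasi-smooth of relative virtual dimension $np$, and it is smooth if $Z$ is smooth. Indeed, near any finite set of points, $Z\subset\mathbb P^M$ is the zero locus of $M-n$ functions. So $\operatorname{Map}(D,Z)$ is locally the zero locus of $p(M-n)$ functions on the smooth scheme $\operatorname{Map}(D,\mathbb P^M)$.

The constant maps form a closed $G$-invariant subset. Write $\operatorname{Map}^\circ$ for its complement, and set
$$H=[\operatorname{Map}^\circ(D,Z)/G],\qquad Y=H\times_{[\mathbb A^2/G]}[D/G].$$
Both stacks have virtual dimension $np$, and $Y\to H$ is finite and flat of degree $p$.

The locus $x=0$ is a slice for the action of $\mathbb G_a$ on $D$. Hence
$$Y=[\operatorname{Map}^\circ(D_0,Z)/\mathbb G_m],\qquad D_0=\{\Psi(x,u)=0\}\to\mathbb A^1_u .$$
Give $x$ and $u$ degree $-1$. Let $\lambda$ be the line bundle on $H$ defined by the character of $G$ for which functions of degree $i$ give sections of $\lambda^i$ on $Y$.

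**Lemma 6.2.** *$Y$ and $H$ are orbifolds.*

*Proof.* The remaining conditions concern truncations, so we work with classical stacks.

*The stack $Y$.* Evaluation at the $p$ sections $x=\nu_ju$ gives an invariant map $\operatorname{Map}(D_0,Z)\to Z^p$. The sets $U^p$, with $U\subset Z$ affine open, cover $Z^p$. The preimage of $U^p$ is $\operatorname{Map}(D_0,U)=\operatorname{Spec}\mathcal R$, for a $\mathbb Z$-graded ring $\mathcal R$.

The universal map pulls a function $g$ on $U$ back to
$$\sum_{i=0}^{p-1}g_i\prod_{j<i}(x-\nu_ju),\qquad g_i\in\mathcal R_i .$$
As $g$ runs over finitely many generators of $\mathcal O(U)$, the elements $u$ and $g_i$ generate $\mathcal R$. The constant maps are the common zeros of the $g_i$ with $i>0$, or equivalently of $\mathcal R_{>0}$.

The differences of the $\nu_j$ are units. So by Newton interpolation, $u^ig_i$ is a $\mathbb Z[\zeta]$-linear combination of the $p$ values of $g$, and it comes from $\mathcal O(U^p)$. Therefore $\mathcal R_{\ge0}$ is generated over $\mathcal O(U^p)$ by the elements $u^ag_i$ with $0\le a<i$. These have degrees between $1$ and $p-1$.

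The inclusion $\mathcal R_{\ge0}\subset\mathcal R$ becomes an equality after inverting any homogeneous element of positive degree. So $Y$ is the stacky Proj over $Z^p$ of the algebra $\mathcal R_{\ge0}$. Locally on $Z^p$ it is closed in a weighted projective stack with weights less than $p$. Its coarse space is the ordinary Proj. Hence $Y$ is an orbifold.

*Properness and stabilizers of $H$.* Since $Y\to H$ is finite, flat and surjective, and $Y$ is proper, $H$ is proper. Every geometric point of $H$ lifts to $Y$. So it is represented by a point $(u,0)\in\mathbb A^2$ and a non-constant map $f$. Let $\Gamma\subset G$ be its stabilizer, a finite group scheme.

Suppose $u\ne0$. The stabilizer of $(u,0)$ in $G$ is defined by $\Psi(a,u)=0$ and $z(u+\varpi a)=u$. It is a constant group of order $p$, and it acts transitively on the $p$ points of the fibre of $D$. Since $f$ is not constant, $\Gamma$ is trivial.

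Suppose $u=0$. The stabilizer of $(0,0)$ is defined by $\varpi a=a^p=0$. In characteristic different from $p$, this group is $\mathbb G_m$.

In characteristic $p$ it is $\alpha_p\rtimes\mathbb G_m$. An element of $\operatorname{Lie}\Gamma$ is then a vector field $(\alpha x+\beta)\partial_x$ that kills, modulo $x^p$, some non-constant polynomial $g$ of degree less than $p$. Here $g'\ne0$, and $xg'\not\equiv0\pmod{x^p}$. If $\beta\ne0$, then $\alpha x+\beta$ is a unit, which is impossible. So $\beta=0$, and then $\alpha=0$. Thus $\Gamma$ is étale, and it lies in the reduced subgroup $\mathbb G_m$.

In every case $\Gamma\subset\mathbb G_m$. So $\Gamma$ is the stabilizer of the chosen point of $Y$, which is $\mu_r$ with $r<p$.

*Projectivity.* Let $L$ be ample on $Y$. The scheme $Y\times_HY$ over $Y$ is a relative divisor in an affine line bundle, and it is the sum of the $p$ sections $x=\nu_ju$. Composing these sections with the other projection gives finite maps $\phi_j:Y\to Y$. The pullback of $\operatorname{Nm}_{Y/H}L$ to $Y$ is therefore $\bigotimes_j\phi_j^*L$, which is ample. Ampleness descends along the finite surjection between the proper coarse spaces. So the coarse space of $H$ is projective. ∎

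### 6.2. The formula

Put $t=c_1(\lambda)$ and $e=n(p-1)\ge1$. Theorem 6.1 follows from the next identity.

**Proposition 6.3.** *In $A$ we have*
$$[Z]=-\,p\,\big((p-1)!\big)^n\int_Ht^{e}.$$

*Proof.* The group $G$ acts on the $x$-line by affine transformations. This defines a bundle $\mathbb P(\mathcal E)\to H$, with $\mathcal E$ of rank two. The stack $Y$ is cut out of it by the homogenization of the monic polynomial $\Psi(x,u)-w$. This is a section of $\mathcal O(p)$ twisted by a line bundle from $H$. By Proposition 5.1(b) and (c),
$$\int_Yt^e=p\int_Ht^e .$$

The function $u$ is a section of $\lambda^{-1}$ on $Y$. Its zero locus is $E=[J(Z)^\circ/\mathbb G_m]$. Here $J(Z)=\operatorname{Map}(\operatorname{Spec}R[x]/x^p,Z)$ is the derived jet scheme, and $\circ$ removes the constant jets. Hence
$$\int_Yt^e=-\int_Et^{e-1}.$$
It remains to prove
$$\int_Et^{e-1}=\big((p-1)!\big)^{-n}[Z].\tag{6.2}$$

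Embed $Z$ in a smooth projective $R$-scheme $W$ of relative dimension $M$. For $\mathcal Sm$, take $W=Z$. Let $\mathcal N$ be the normal bundle, of rank $M-n$, and let $\mathcal T=T_{W/R}|_Z$. Put $J'=J(W)\times_WZ$. Locally on $Z$, this is an affine space with $M$ coordinates in each degree $1,\dots,p-1$.

For $K>0$, let $\mathbb A^K$ have coordinates of degree one, and put
$$\bar E=\big[\big((J'\times\mathbb A^K)\smallsetminus(Z\times0)\big)/\mathbb G_m\big].$$
This is an orbifold, smooth over $Z$. We describe two of its substacks by successive equations.

*(i) The substack $E$.* First impose the $K$ coordinates of $\mathbb A^K$, which are sections of $\lambda$. Next, let $J_i$ classify jets in $W$ together with a lift to $Z$ modulo $x^{i+1}$. Then $J_0=J'$ and $J_{p-1}=J(Z)$.

For $i\ge1$, the map $R[x]/x^{i+1}\to R[x]/x^i$ is a square-zero extension by the line spanned by $x^i$. The cotangent complex of $Z\to W$ is $\mathcal N^\vee[1]$. So the obstruction to extending a lift is a section of $\mathcal N\otimes\lambda^i$, and an extension is a nullhomotopy of that section. Thus $J_i$ is the derived zero locus of this section in $J_{i-1}$. The construction is natural, hence equivariant.

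*(ii) The substack $Z\times\mathbb P^{K-1}$ of constant jets.* Impose in turn the vanishing of the coefficients of $x,x^2,\dots,x^{p-1}$. Once the earlier coefficients vanish, the coefficient of $x^i$ is a section of $\mathcal T\otimes\lambda^i$. Its components are local coordinates of $J'$ over $Z$.

Now pull everything back to a tower of projective bundles $F\to Z$ on which $\mathcal N$ and $\mathcal T$ are flagged, with quotient classes $n_a$ and $\tau_b$. Let $\beta\in\operatorname{Sym}(F)$ be the product of the hyperplane classes of the tower, each raised to its fibre dimension. By Proposition 5.1(c), integrals are unchanged when we pull back to $F$ and multiply by $\beta$.

Using the flags, (i) and (ii) become chains of divisors. For $\mathcal Sm$ all these divisors are smooth, because $\mathcal N=0$ and the remaining equations are coordinates. The two chains have classes $t^KP(t)$ and $Q(t)$, where
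$$P(t)=\prod_{i=1}^{p-1}\prod_{a=1}^{M-n}(it+n_a),\qquad Q(t)=\prod_{i=1}^{p-1}\prod_{b=1}^{M}(it+\tau_b).$$
The leading coefficient of $Q$ is a unit of $\mathbb Z_{(p)}$, so we can divide:
$$t^{e-1+K}P(t)=Q(t)g(t)+\rho(t).$$
The quotient $g$ has degree $K-1$ and leading coefficient $((p-1)!)^{-n}$. The coefficients of $\rho$ have degree at least $K$ in $\operatorname{Sym}(F)\otimes\mathbb Z_{(p)}$.

Take $K>\dim F$. Then $\beta\rho(t)$ integrates to zero on $\bar E_F$: cut $F$ down to the empty scheme as in Lemma 3.1, and apply Proposition 5.1(b) to the preimages under the smooth map $\bar E_F\to F$. Therefore
$$\int_Et^{e-1}=\int_{\bar E_F}\beta\,t^{e-1+K}P(t)=\int_{\bar E_F}\beta\,Q(t)g(t)=[F\times\mathbb P^{K-1};\beta g(t)].$$
By Proposition 3.2 the last class is $((p-1)!)^{-n}[Z]$. This proves (6.2). ∎

## 7. Proofs of the main theorems

A $p$-divisible $\mathbb Z_{(p)}$-module killed by a nonzero integer is zero. So Propositions 4.1 and 4.3 and Theorem 6.1 give
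$$A_n(R)=0\qquad(n>0),\tag{7.1}$$
both for $\mathcal Q$ and for $\mathcal Sm$ over an infinite field.

**Proof of Theorem B.** Take $\mathcal C=\mathcal Sm$. Suppose first that $k$ is finite. Fix primes $p\ne q$, and let $k_\infty$ be the union of the extensions $k_i$ of $q$-power degree. Generators and relations descend to finite levels, so $A_*(k_\infty)=\varinjlim A_*(k_i)$. By (6.1), the map $A_*(k)\to A_*(k_\infty)$ is injective after localization at $p$. So for every field, (7.1) holds and $A_0(k)$ is generated by $[\operatorname{Spec}k]$.

By definition, $\Omega^{LM}_*(k)$ is generated over $\mathbb L$ by smooth projective varieties with lists of line bundles. It vanishes in negative degrees, and it satisfies (Sect) and the universal formal group law. Modulo $\mathbb L_{>0}$ this law is additive. So $\Omega^{LM}_*(k)/\mathbb L_{>0}$ is a quotient of $A_*(k)$.

By induction on degree, $\Omega^{LM}_*(k)$ is generated over $\mathbb L$ by $1$. Injectivity is proved in [LM, §4.3]. ∎

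**Proof of Theorem A.** *The ring is bounded below.* Let $G^\varepsilon\subset\Omega_*(R)$ be the $\mathbb L$-submodule generated by the pushforwards of monomials $c_1(L_1)\cdots c_1(L_r)$ from connected $V\in\mathcal Q_\varepsilon$.

Such a monomial vanishes if $r>\dim V$. Indeed, by (F1), each $c_1(L)$ is a power series without constant term in classes of divisors that contain no component of $V$. So the claim follows by induction on $\dim V$. Hence $G^\varepsilon_n=0$ for $n<-\varepsilon$.

By (F1), $G^\varepsilon/\mathbb L_{>0}G^\varepsilon$ is a quotient of the additive theory of $\mathcal Q_\varepsilon$. Proposition 4.2 and induction on degree give $G^\varepsilon_n=0$ for $n<-\dim R$. Since $\Omega_*(R)=\bigcup_\varepsilon G^\varepsilon$, the ring $\Omega_*(R)$ is bounded below.

*Generators.* The module $\Omega_*(R)/\mathbb L_{>0}$ is a quotient of the additive theory of $\mathcal Q$. That theory is concentrated in degrees $-\delta,\dots,0$, by Proposition 4.3(1) and (7.1). The graded Nakayama lemma gives part (1).

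Suppose $\delta\le1$. Then $(n+\delta)!=1$ for $-\delta\le n\le0$. By Proposition 4.3(2), $\Omega_*(R)$ is generated over $\mathbb L$ by $1$ and the classes $c_1(L)$. Since $\Omega_n(R)=0$ for $n\le-2$, the map $L\mapsto c_1(L)$ is additive. So the map in part (2) is well defined and surjective.

*Injectivity.* Compose the total Landweber–Novikov operation with the map to $K_0$, as in [A2, §2.3]. This gives a ring homomorphism
$$\kappa:\Omega_*(R)\to K_0(R)[b_1,b_2,\dots],\qquad\kappa(c_1(L))=\sum_{i\ge0}b_i\,(1-[L^\vee])^{i+1},\quad b_0=1,$$
which factors through Annala's quotient. On $\mathbb L$ it is the $K$-theory Hurewicz map $\mathbb L\to\mathbb Z[b]$. By the Hattori–Stong theorem [Ha], [St], this map embeds each $\mathbb L_n$ as a direct summand of the abelian group $\mathbb Z[b]$.

The determinant of $(1-[L^\vee])^j$ is $L$ for $j=1$ and is trivial for $j\ge2$. So the map in part (2), followed by $\kappa$ and then by $(\operatorname{rank},\det)$, is
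$$(a,\ a'\otimes L)\longmapsto(\kappa(a),\ \kappa(a')\otimes L)\ \in\ \mathbb Z[b]\oplus(\mathbb Z[b]\otimes\operatorname{Pic}R).$$
This is injective in each degree. That proves part (2), both for $\Omega_*(R)$ and for Annala's quotient. ∎
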